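\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bT}{\mathbb T}
\newcommand{\sE}{\mathsf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\G}{\mathcal G}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Directed polymer on a cylinder of any size]{High temperature asymptotics of the directed polymer on a cylinder of any size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the high temperature asymptotics of the free energy of the directed polymer on a cylinder, in every dimension and uniformly in the size $L$, the whole space included. The environment is Gaussian, white in time and smooth in space. For $d\ne2$, we show that the expansion found by Brunet, Gu and Komorowski for fixed $L$ is uniform in $L$. For $d=2$ it is not, and the free energy is described by a universal function of the ratio of $L$ to an explicit correlation length. In particular, the free energy in the plane is asymptotic to a constant times $e^{-4\pi/\beta^2}$, with an explicit dependence on the covariance of the noise.
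\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}

Let $R\in C_c^\infty(\R^d)$ be non-negative and positive definite, with $\int R=1$. Fix $L_0\ge2$ such that $\supp R\subset[-L_0/2,L_0/2]^d$. For $L\ge L_0$, let $\bT_L^d=\R^d/L\Z^d$ and $R_L=\sum_{n\in\Z^d}R(\cdot+Ln)$. We allow $L=\infty$, with $\bT^d_\infty=\R^d$ and $R_\infty=R$. Consider the stochastic heat equation
\begin{equation}\label{e.she}
\partial_tu=\tfrac12\Delta u+\beta uV,\qquad t>0,\ x\in\bT_L^d,
\end{equation}
where $V$ is a centered Gaussian noise with covariance $\delta(t-t')R_L(x-x')$. With $\bE$ the expectation over a Brownian motion $B$ started at $0$, the partition function and the free energy are
\begin{equation}\label{e.free}
Z_t^L=\bE\exp\Big\{\beta\int_0^tV(t',B_{t'})dt'-\frac12\beta^2R(0)t\Big\},\qquad
\gamma_L(\beta)=\lim_{t\to\infty}\frac1t\E\log Z_t^L .
\end{equation}
The limit exists by superadditivity. Brunet, Gu and Komorowski \cite[Theorem 1.1]{BGK} proved that, for each \emph{fixed} $L<\infty$,
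\begin{equation}\label{e.BGK}
\gamma_L(\beta)=\gamma_L^{(2)}\beta^2+\gamma_L^{(4)}\beta^4+O_L(\beta^6),
\end{equation}
where, with $\hat R(\xi)=\int R(x)e^{-2\pi i\xi\cdot x}dx$,
\[
\gamma_L^{(2)}=-\frac1{2L^d},\qquad
\gamma_L^{(4)}=-\frac1{8\pi^2L^{2d-2}}\sum_{0\ne n\in\Z^d}\frac{\hat R(n/L)^2}{|n|^2}.
\]
They then let $L\to\infty$ in $\gamma_L^{(4)}$. Our aim is to remove every restriction on the relative size of $\beta$ and $L$.

We need two definitions. In $d=2$, the correlation length is
\begin{equation}\label{e.ell}
\ell_\beta=\exp\Big\{\frac{2\pi}{\beta^2}+\iint R(x)R(y)\log|x-y|\,dxdy\Big\}.
\end{equation}
In any dimension, for $t\in[0,\infty]$ and $B$ a Brownian motion in $\R^d$, let
\begin{equation}\label{e.q}
q_t(x)=\bE\exp\Big\{\beta^2\int_0^tR(x+\sqrt2B_{t'})dt'\Big\},\qquad a(t)=\beta^2\int_{\R^d}R\,q_t .
\end{equation}
Both are increasing in $t$. Unless stated otherwise, the constants $C,c>0$ depend only on $d$, $R$ and $L_0$.

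\begin{theorem}\label{t.main}
\textup{(i)} Let $d=1$. For all $\beta\in(0,1]$ and $L\in[L_0,\infty)$,
\begin{equation}\label{e.d1}
\big|\gamma_L(\beta)-\gamma_L^{(2)}\beta^2-\gamma_L^{(4)}\beta^4\big|\le C\beta^6 .
\end{equation}
Moreover, uniformly in $L\in[L_0,\infty]$,
\begin{equation}\label{e.d1b}
\gamma_L(\beta)=-\Big(\frac{\beta^2}{2L}+\frac{\beta^4}{24}\Big)\big(1+O(\beta^2)\big).
\end{equation}

\textup{(ii)} Let $d=2$. There is a continuous function $\Phi:(0,\infty]\to(0,\infty)$, which does not depend on $R$, such that
\begin{equation}\label{e.d2}
\lim_{\beta\to0}\ \sup_{L\in[L_0,\infty]}\Big|\frac{\ell_\beta^2\,\gamma_L(\beta)}{\Phi(L/\ell_\beta)}+1\Big|=0 .
\end{equation}
It satisfies
\begin{equation}\label{e.Phi}
\Phi(s)\sim\frac{\pi}{s^2\log(1/s)}\ \text{ as }s\to0,\qquad 0\le\Phi(s)-\Phi(\infty)\le Cs^{-1/2}\ \text{ for }s\ge1 .
\end{equation}

\textup{(iii)} Let $d\ge3$. For all $\beta\le c$ and $L\in[L_0,\infty)$,
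\begin{equation}\label{e.d3}
\big|\gamma_L(\beta)-\gamma_L^{(2)}\beta^2-\gamma_L^{(4)}\beta^4\big|\le C\beta^6L^{-d}.
\end{equation}
For every $\beta>0$, we have $\lim_{L\to\infty}L^d\gamma_L(\beta)=-\frac12a(\infty)$. This limit is finite if and only if $\sup_t\E(Z_t^\infty)^2<\infty$.
\end{theorem}

The case $L=\infty$ of \eqref{e.d2} reads
\begin{equation}\label{e.plane}
\gamma_\infty(\beta)\sim-\Phi(\infty)\exp\Big\{-\frac{4\pi}{\beta^2}-2\iint R(x)R(y)\log|x-y|\,dxdy\Big\},
\end{equation}
with a universal constant $\Phi(\infty)\in(0,\infty)$. At the other end, if $\beta\to0$ and $\beta^2\log L\to2\pi\hat\beta^2$ with $\hat\beta<1$, then $\gamma_L(\beta)\sim-\beta^2/(2L^2(1-\hat\beta^2))$.

The link between the cylinder and the whole space is the following estimate, which holds at all temperatures.

\begin{theorem}\label{t.comp}
There is $C_d$, depending only on $d$, such that for all $\beta>0$, $L\in[L_0,\infty)$ and $\theta\in(0,1)$,
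\[
\gamma_L(\beta)\le\gamma_\infty(\beta)\le(1-\theta)\gamma_L(\beta)+\frac{C_d}{\theta^3L^2}.
\]
\end{theorem}

\subsection{Context}

Most earlier results concern lattice polymers on the whole space. In $d=1$, Lacoin \cite{Lac} identified the exponent $4$, and Nakashima \cite{Nak} found the constant, with an error $o(\beta^4)$. For the present model, \eqref{e.d1b} gives the error $O(\beta^6)$. In $d=2$, Berger and Lacoin \cite{BL} found the asymptotics of $\log|\gamma_\infty|$. The upper bound of Berger, Caravenna and Turchi \cite{BCT} and the lower bound of Berger and Nakajima \cite{BN} then determined $\gamma_\infty$ up to multiplicative constants. To our knowledge, an asymptotic equivalence such as \eqref{e.plane} was not known for any planar polymer model, and no asymptotics uniform in $L$ were known for a smooth noise. For the $1+1$ white noise, the free energy equals $-\frac{\beta^2}{2L}-\frac{\beta^4}{24}$ exactly \cite[Proposition 4.1]{BGK}.

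For the expansions we use the PDE hierarchy of \cite{GH,BGK}. In $d=1$, perturbing it around the uniform density works only when $\beta^2L\ll1$. We therefore weight the endpoint density by the exponential of an independent Brownian bridge and integrate by parts. This produces the white noise value plus an explicit error term. Related Gaussian computations appear in the work of Funaki and Quastel \cite{FQ} and of Gu and Quastel \cite{GQ} on the invariant measure of the KPZ equation.

Our second tool is a Gaussian convexity theorem of Chen \cite{Chen}. Liu and Xie \cite{LX} brought it to directed polymers, and the inequalities \eqref{e.C1} and \eqref{e.C2} below, hence also the lower bound in Lemma~\ref{l.sand}, are instances of their moment comparison. Theorem~\ref{t.comp} combines it with a fractional moment argument in the spirit of \cite{CV,Lac}.

In $d=2$, we also use the critical stochastic heat flow of Caravenna, Sun and Zygouras \cite{CSZ}, in the formulation of Tsai \cite{Tsai}. Convergence to this flow concerns the plane and bounded rescaled times. The work here is to transfer it to the torus, and to exchange the limit $\beta\to0$ with the limits of large time and large size. The energy used for the first exchange is close to the logarithmic energy of \cite{BN}.

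Section~\ref{s.hier} derives the weighted hierarchy. Section~\ref{s.gauss} contains the Gaussian comparisons and the proof of Theorem~\ref{t.comp}. Theorem~\ref{t.main} is proved in Section~\ref{s.not2} for $d\ne2$ and in Section~\ref{s.two} for $d=2$. Section~\ref{s.disc} discusses the white noise limit and what remains open.

\section{Endpoint distributions and a weighted PDE hierarchy}\label{s.hier}

Let $L<\infty$. We use the following facts from \cite{GK}; see also \cite[Proposition 2.1]{BGK}. The endpoint density $\rho(t)=u(t)/\int u(t)$ is a Markov process with a unique invariant law, carried by positive continuous densities. The limit in \eqref{e.free} is the same for every law of the starting point. If $\varrho$ has the invariant law, then
\begin{equation}\label{e.overlap}
\gamma_L(\beta)=-\frac{\beta^2}2\E\iint R_L(x-y)\varrho(x)\varrho(y)dxdy.
\end{equation}

Given a smooth function $b$ on $\bT_L^d$, set
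\[
\mu=\frac{\varrho e^b}{\int\varrho e^b},\qquad U=\tfrac12(\Delta b+|\nabla b|^2).
\]
Let $\la\cdot\ra$ be the average over independent samples $x_1,x_2,\dots$ from $\mu$, and let $\sE=\E\la\cdot\ra$. We write $U_i=U(x_i)$ and $R_{ij}=R_L(x_i-x_j)$, and similarly for other functions.

\begin{lemma}\label{l.hier}
We have $\gamma_L(\beta)=\sE[U_1-\frac12\beta^2R_{12}]$. For every smooth $F(x_1,\dots,x_n)$,
\begin{equation}\label{e.hier}
\sE\Big[\tfrac12\Delta F+\sum_{i\le n}\nabla b(x_i)\cdot\nabla_iF+F\Big(\sum_{i\le n}U_i-nU_{n+1}\Big)+\beta^2F\mathcal K_n\Big]=0,
\end{equation}
where $\mathcal K_n=\sum_{i<j\le n}R_{ij}-n\sum_{i\le n}R_{i,n+1}+\frac{n(n+1)}2R_{n+1,n+2}$.
\end{lemma}

\begin{proof}
Start \eqref{e.she} from $\varrho$ and let $w=ue^b$. For smooth $g$, the process $\int wg$ has drift $\int w(\frac12\Delta g+\nabla b\cdot\nabla g+Ug)$ and noise term $\beta\int wgV$. Apply It\^o's formula to the stationary process $\int Fw^{\otimes n}/(\int w)^n$. Its martingale part has a bounded rate of quadratic variation, and its mean drift is the left side of \eqref{e.hier}, which must therefore vanish.

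In the same way, $\log\int w$ has mean drift $\sE[U_1-\frac12\beta^2R_{12}]$. It differs from $\log\int u$ by the bounded stationary process $\log\int\rho e^b$. So its mean drift does not depend on $b$, and equals $\gamma_L(\beta)$ by \eqref{e.overlap}.
\end{proof}

The case $b=0$ is the hierarchy of \cite{BGK}. Used with supremum norms, it gives the dependence on $L$ of the remainder in \eqref{e.BGK}. Let $g_L=\int_0^{L^2}(1+t)^{-d/2}dt$. This is of order $\log L$ for $d=2$ and bounded for $d\ge3$.

\begin{proposition}\label{p.pert}
We have $|\gamma_L^{(4)}|\le Cg_LL^{-d}$. If $\beta^2g_L\le c$, then
\[
\big|\gamma_L(\beta)-\gamma_L^{(2)}\beta^2-\gamma_L^{(4)}\beta^4\big|\le C\beta^6g_L^2L^{-d}.
\]
\end{proposition}

\begin{proof}
Take $b=0$. Let $F$ be a smooth function of $n\le4$ variables with $|F|\le MR_{ij}$ for some $i\ne j$, and let $\bar F$ be its uniform average. Then $\|e^{t\Delta/2}F-\bar F\|_\infty$ is at most $CM(1+t)^{-d/2}$ for $t\le L^2$, and at most $CML^{-d}e^{-t/L^2}$ for $t\ge L^2$. Hence $\Psi=\int_0^\infty(e^{t\Delta/2}F-\bar F)dt$ satisfies $\|\Psi\|_\infty\le CMg_L$ and $\frac12\Delta\Psi=\bar F-F$. By \eqref{e.hier},
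\begin{equation}\label{e.dev}
\sE F-\bar F=\beta^2\sE[\Psi\mathcal K_n],\qquad|\sE F-\bar F|\le CM\beta^2g_L\,\sE R_{12}.
\end{equation}
For $F=R_{12}$, we have $\Psi=\chi_{12}$, where $\Delta\chi=L^{-d}-R_L$, $\int\chi=0$ and $\|\chi\|_\infty\le Cg_L$. We obtain $\sE R_{12}\le2L^{-d}$ if $c$ is small, and
\[
\sE R_{12}=L^{-d}+\beta^2\sE[\chi_{12}(R_{12}-4R_{13}+3R_{34})].
\]
By \eqref{e.dev} again, each of the three expectations on the right is within $C\beta^2g_L^2L^{-d}$ of the corresponding uniform average. The last two averages vanish, since $\int\chi=0$. The first is $L^{-d}\int\chi R_L=O(g_LL^{-d})$, and it equals $-2\gamma_L^{(4)}$ by Parseval's identity. Now use \eqref{e.overlap}.
\end{proof}

\section{Gaussian comparisons and proof of Theorem~\ref{t.comp}}\label{s.gauss}

By a \emph{chaos} with covariance $K$ we mean a variable $Y=\int e^{X(\omega)-K(\omega,\omega)/2}\,\nu(d\omega)$, where $\nu$ is a finite non-zero measure and $X$ is a centered Gaussian field with bounded covariance $K$. For instance, $Z_t^L$ is a chaos over paths in $\R^d$, with $K(B,B')=\beta^2\int_0^tR_L(B-B')$.

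Kahane's inequality \cite{Kah} states that if $Y,Y'$ have the same $\nu$ and $K\le K'$ pointwise, then $\E F(Y)\le\E F(Y')$ for every convex $F$ with polynomial growth at $0$ and $\infty$.

Chen's theorem \cite[Theorem 1]{Chen} states that if $f$ is a convex function of a Gaussian vector and has exponential moments, then $p\mapsto p^{-1}\log\E e^{pf}$ is convex on $\R$, the value at $0$ being $\E f$. The conclusion holds for $f=\log Y$. Indeed, expand $X$ in independent Gaussians and let $Y_n$ be the conditional expectation of $Y$ given the first $n$ of them. Then $\log Y_n$ is a convex function of these, and $Y_n\to Y$ with moments of every real order bounded. Convexity at the triples $(0,1,2)$, $(0,\theta,1)$ and $(-1,1,2)$ gives, as in \cite{LX},
\begin{gather}
\E\log Y\ge2\log\E Y-\tfrac12\log\E Y^2,\label{e.C1}\\
\E Y^\theta\le e^{\theta(1-\theta)\E\log Y}(\E Y)^{\theta^2}\quad(0<\theta<1),\qquad
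\E Y^{-1}\le\frac{\E Y^2}{(\E Y)^3}.\label{e.C2}
\end{gather}

\begin{proof}[Proof of Theorem~\ref{t.comp}]
The first inequality follows from $R\le R_L$ and Kahane's inequality. For the second, we sort the paths into classes too narrow to feel the periodicity.

Let $h=L/8$ and $\tau=\theta^2h^2/(4d)$, and measure distances in the maximum norm. Divide $[0,n\tau]$ into $n$ blocks of length $\tau$. Let $m_k$ be the least $m\ge1$ such that, on each of the $m$ equal subintervals of the $k$th block, $B$ stays within distance $h$ of its position at the left endpoint. The class $\xi$ of a path records $m_1,\dots,m_n$ and, at each of these left endpoints, the half-open cube of the grid $h\Z^d$ that contains $B$.

Consecutive cubes are equal or adjacent, so at most $3^{d\sum m_k}$ classes share given values of the $m_k$. The $m_k$ are i.i.d. If $m_k=m\ge2$, the division into $m-1$ parts fails. Hence $\bP(m_k=m)\le2dm\,e^{-(m-1)h^2/(2\tau)}$ for all $m\ge1$, and
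\[
\sum_\xi\bP(\xi)^{\theta^2}\le\Big(\sum_{m\ge1}3^{dm}\,2dm\,e^{-2d(m-1)}\Big)^n=:A_d^n,\qquad A_d<\infty.
\]

Let $Z^L(\xi)$ be the contribution of the class $\xi$ to $Z^L_{n\tau}$. Two paths in one class stay within distance $3h$ of each other, and $R_L=R$ on $[-3h,3h]^d$. So $Z^\infty(\xi)$ has the same law as $Z^L(\xi)$, which is at most $Z^L_{n\tau}$. By Jensen's inequality and \eqref{e.C2},
\[
\theta\,\E\log Z^\infty_{n\tau}\le\log\sum_\xi\E Z^\infty(\xi)^\theta\le\theta(1-\theta)\E\log Z^L_{n\tau}+n\log A_d .
\]
Divide by $\theta n\tau$ and let $n\to\infty$.
\end{proof}

For $L<\infty$, let $\bar Z_T$ be the partition function with a uniform starting point, and let $f_L(T)=\E\log\bar Z_T$. Let $\lambda_L$ be the top eigenvalue of $\Delta+\beta^2R_L$ on $\bT_L^d$.

\begin{lemma}\label{l.sand}
For all $T>0$, we have $-\frac12\lambda_L\le\gamma_L(\beta)\le f_L(T)/T\le0$.
\end{lemma}

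\begin{proof}
The difference of two Brownian motions has generator $\Delta$, so $\E\bar Z_T^2\le e^{\lambda_LT}$. By \eqref{e.C1}, $f_L(T)\ge-\lambda_LT/2$, and letting $T\to\infty$ gives the first inequality. Next, the mean logarithm of the partition function is a concave and translation invariant function of the law of the starting point. It is therefore maximal at the uniform law. When that law is $\varrho$, its average is $T\gamma_L(\beta)$. The last inequality is Jensen's.
\end{proof}

We will bound $\lambda_L$ by the following test. Let $G_\lambda^L=(\lambda-\Delta)^{-1}$ on $\bT^d_L$, and let $g$ be smooth and positive. Then
\begin{equation}\label{e.test}
G^L_\lambda(\beta^2R_Lg)\le g\ \text{ on }\supp R_L\quad\Longrightarrow\quad\lambda_L\le\lambda .
\end{equation}
Indeed, $\psi=G_\lambda^L(\beta^2R_Lg)>0$ then satisfies $(\Delta+\beta^2R_L)\psi\le\lambda\psi$, and we integrate against the positive top eigenfunction. If $p_t$ is the kernel of $e^{t\Delta}$ on $\R^d$ and $p_t^L$ is its periodization, we have the standard bound
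\begin{equation}\label{e.heat}
p_t^L(x)\le p_t(x)1_{t\le L^2}+L^{-d}(1+Ce^{-t/L^2}),\qquad x\in[-L/2,L/2]^d .
\end{equation}

For an upper bound on $\gamma_L$, let $Y_{T,w}$ be the partition function on $\R^d$ at time $T$, with starting point uniform in $[0,w)^d$.

\begin{lemma}\label{l.box}
If $L=mw$ with $m$ a positive integer, then
\[
L^d\gamma_L(\beta)\le-\Big(1-C\frac{1+\sqrt T}w\Big)\frac1{2T}\int_0^Ta(t)dt+\frac{w^d\,\E Y_{T,w}^3}{3Tm^d}.
\]
\end{lemma}

\begin{proof}
Cut $[0,L)^d$ into $N=m^d$ boxes of side $w$, and give the paths starting in each box their own independent copy of the noise on $\R^d$. This lowers the covariance, and turns $\bar Z_T$ into the average of $N$ independent copies of $Y=Y_{T,w}$. By Lemma~\ref{l.sand}, Kahane's inequality and the bound $\log(1+x)\le x-x^2/2+x^3/3$,
\[
T\gamma_L(\beta)\le-\frac{\Var Y}{2N}+\frac{\E Y^3}{3N^2}.
\]
Now $w^d\Var Y=\int(q_T(x)-1)\prod_i(1-|x_i|/w)_+\,dx$. By Duhamel's formula, $q_T-1=\int_0^Tp_{T-t}*(\beta^2Rq_t)dt$. This non-negative function has mass $\int_0^Ta$, and its first absolute moment is at most $C(1+\sqrt T)\int_0^Ta$. The claim follows.
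\end{proof}

\section{Proof of Theorem~\ref{t.main} for $d\ne2$}\label{s.not2}

\subsection{The case $d=1$}

Let $\mathcal B$ be a Brownian bridge on $[0,L]$ minus its spatial average, independent of $\varrho$. It is a stationary field on $\bT_L$. Let $\eta_\kappa\ge0$ be a smooth even mollifier supported in $[-\kappa,\kappa]$, and let $\delta_\kappa=\eta_\kappa*\eta_\kappa$. We apply Lemma~\ref{l.hier} with $b=\beta\,\eta_\kappa*\mathcal B$, and include the average over $b$ in $\E$ and $\sE$. We have
\[
\E[b'(x)b(y)]=-\beta^2\sigma(x-y),\qquad\sigma=\delta_\kappa*\sigma^0,\qquad\sigma^0(x)=\tfrac12-\tfrac xL\ \text{ on }(0,L).
\]
The function $\sigma$ is odd, $|\sigma|\le\frac12$, and $\sigma'=\delta_\kappa-1/L$. Set
\[
A=\delta_\kappa-R_L,\qquad\Sigma=\sigma_{12}+\sigma_{23}+\sigma_{31},\qquad v=\mu-1/L .
\]

Below, $o(1)$ refers to $\kappa\to0$ with $\beta$ and $L$ fixed. In this limit, $\mu$ converges uniformly. It is dominated by $\|\varrho\|_\infty e^{2\beta\|\mathcal B\|_\infty}$, which has all moments by \cite[Proposition 2.1]{BGK}. Hence $\sE(\delta_\kappa)_{12}=\E\|\mu\|_2^2+o(1)$. Also $\sE\Sigma^2=\frac14+o(1)$, because $\sigma^0_{12}+\sigma^0_{23}+\sigma^0_{31}=\pm\frac12$ for any three distinct points of the circle.

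\emph{Step 1: two identities.} For $i\le n$, let $S_i^n=\sum_{j\le n}\sigma_{ij}-n\sigma_{i,n+1}$. For a deterministic $F(x_1,\dots,x_n)$, Gaussian integration by parts gives
\begin{align*}
\sE[Fb'(x_i)]&=-\beta^2\sE[FS_i^n],\\
\sE[Fb'(x_i)^2]&=\beta^2\sigma'(0)\sE F+\beta^4\sE[FS_i^nS_i^{n+1}],\\
\sE[Fb''(x_i)]&=-\beta^2\sE\Big[F\Big(\sum_{j\le n}\sigma'_{ij}-n\sigma'_{i,n+1}\Big)\Big].
\end{align*}
When the last two lines are added, the divergent term $\sigma'(0)$ cancels:
\begin{equation}\label{e.U}
2\sE[FU_i]=-\beta^2\sE\Big[F\Big(\sum_{j\le n,\,j\ne i}\sigma'_{ij}-n\sigma'_{i,n+1}\Big)\Big]+\beta^4\sE[FS_i^nS_i^{n+1}].
\end{equation}
Take $n=1$ and $F=1$. By exchangeability, $\sE[S_1^1S_1^2]=-\sE[\sigma_{12}^2-2\sigma_{12}\sigma_{13}]=-\frac13\sE\Sigma^2$. So Lemma~\ref{l.hier} yields
\begin{equation}\label{e.id1}
\gamma_L(\beta)=-\frac{\beta^2}{2L}-\frac{\beta^4}{24}+\frac{\beta^2}2\sE A_{12}+o(1).
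\end{equation}
Next, take $F=\chi_{12}$ in \eqref{e.hier}, with $\chi$ smooth and even. We use $S_1^2-S_2^2=2\Sigma$ for the gradient term. We use \eqref{e.U} with $n=2$ for $U_1,U_2$ and with $n=3$ for $U_3$. The terms $1/L$ in $\sigma'$ cancel, and we get
\begin{equation}\label{e.id2}
\sE\chi''_{12}=\beta^2\sE\big[2\chi'_{12}\Sigma+\chi_{12}(A_{12}-4A_{13}+3A_{34})\big]+O(\beta^4\|\chi\|_\infty),
\end{equation}
with an absolute implicit constant.

\emph{Step 2: $\E\|v\|_2^2\le C\beta^2$ for small $\kappa$.} Let $h=\min(L,\frac14\beta^{-2})$ and $\chi=\delta_\kappa*\chi^0$, where $\chi^0(x)=-\frac1{2h}(\frac h2-|x|)_+^2$ on $[-\frac L2,\frac L2]$. Then $\chi''\ge\delta_\kappa-1/h$, $|\chi'|\le\frac12$ and $|\chi|\le h/8$. Write $\mathsf m=\E\|\mu\|_2^2$. Since $\sE|A_{12}|\le2\mathsf m$, \eqref{e.id2} gives, for small $\kappa$,
\[
\mathsf m\le h^{-1}+C\beta^2+2\beta^2h\,\mathsf m .
\]
As $2\beta^2h\le\frac12$, this implies $h\mathsf m\le C$. Inserting that bound on the right gives $\mathsf m\le h^{-1}+C\beta^2\le L^{-1}+C\beta^2$. Finally, $\E\|v\|_2^2=\mathsf m-L^{-1}$.

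\emph{Step 3: the error term.} The functions $\delta_\kappa$ and $R$ are even and have the same mass. So there is an even $\chi$, supported in $[-L_0/2,L_0/2]$, with $\chi''=A$ and $|\chi|+|\chi'|\le C$. We claim that
\begin{equation}\label{e.claim}
\big\la2\chi'_{12}\Sigma+\chi_{12}(A_{12}-4A_{13}+3A_{34})\big\ra=\frac1L\int(2\chi'\sigma+\chi A)+O(\|v\|_2^2).
\end{equation}
For any kernel $k$, we have $|\la k_{12}\ra-L^{-1}\int k|\le\|k\|_1\|v\|_2^2$. This accounts for $2\chi'_{12}\sigma_{12}+\chi_{12}A_{12}$. Since $\int A=0$, it also shows that $\la\chi_{12}A_{34}\ra=O(\|v\|_2^2)$. Next, $A*\mu=A*v$ has mean zero, so
\[
\la\chi_{12}A_{13}\ra=\int\big(v\,(\chi*\mu)+L^{-1}\chi*v\big)\,(A*v)=O(\|v\|_2^2).
\]
For the remaining term, put $k_z=\sigma(\cdot-z)-\sigma$. Then
\[
\la\chi'_{12}(\sigma_{23}+\sigma_{31})\ra=\iint\chi'(z)\,\mu(x)\mu(x-z)\,(k_z*\mu)(x)\,dxdz .
\]
The function $k_z*\mu=k_z*v$ has mean zero, is bounded by $1$, and has $L^2$ norm at most $2|z|\|v\|_2$. Substituting $\mu=L^{-1}+v$ in the other two factors gives the bound $O(\|v\|_2^2)$. This proves \eqref{e.claim}.

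Combine \eqref{e.id1}, \eqref{e.id2}, \eqref{e.claim} and Step 2, and let $\kappa\to0$. We find
\[
\Big|\gamma_L(\beta)+\frac{\beta^2}{2L}+\frac{\beta^4}{24}-\alpha_L\beta^4\Big|\le C\beta^6,\qquad\alpha_L=\lim_{\kappa\to0}\frac1{2L}\int(2\chi'\sigma+\chi A).
\]
Here $\alpha_L$ does not depend on $\beta$, and $|\alpha_L|\le C/L$. Comparison with Proposition~\ref{p.pert} at fixed $L$ shows that $\alpha_L-\frac1{24}=\gamma_L^{(4)}$. This proves \eqref{e.d1}, and \eqref{e.d1b} for finite $L$. The case $L=\infty$ follows because $\gamma_L\to\gamma_\infty$, by Theorem~\ref{t.comp}.\qed

\subsection{The case $d\ge3$}

The bound \eqref{e.d3} is Proposition~\ref{p.pert}. Fix $\beta>0$. In Lemma~\ref{l.box}, take $m=\lfloor L/w_0\rfloor$ and use $\E Y_{T,w}^3\le e^{3\beta^2R(0)T}$. Sending $L$, $w_0$ and $T$ to infinity, in this order, gives $\limsup_LL^d\gamma_L\le-\frac12a(\infty)$. This identifies the limit when $a(\infty)=\infty$.

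Suppose that $a(\infty)<\infty$. By monotone convergence, $q_\infty=1+G*(\beta^2Rq_\infty)$, where $G=\int_0^\infty p_tdt$. So $q_\infty$ is a locally integrable solution of $\Delta q+\beta^2Rq=0$, and is therefore smooth. Let $a'>a(\infty)$ and $\lambda=a'L^{-d}$, and let $g=q_\infty$ on $\supp R$. By \eqref{e.heat}, for large $L$ we have on $\supp R$
\[
G_\lambda^L(\beta^2R_Lg)\le q_\infty-1+a(\infty)\big(1/a'+CL^{2-d}\big)\le g .
\]
By \eqref{e.test} and Lemma~\ref{l.sand}, $L^d\gamma_L\ge-a'/2$ for large $L$, as required.

We have just seen that $a(\infty)<\infty$ implies $\sup_t\E(Z_t^\infty)^2=q_\infty(0)<\infty$. The converse holds since $q_t(x)$ is the mean product of the partition functions started at $0$ and $x$, so that $q_t(x)\le q_t(0)$.\qed

\section{Proof of Theorem~\ref{t.main} for $d=2$}\label{s.two}

Write $\ell=\ell_\beta$. We consider sequences with $\beta\to0$ and $L/\ell\to s$, and treat in turn $s=0$, $s\in(0,\infty)$ and $s=\infty$.

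\subsection{The critical window in the plane}

Let $\beta\to0$ and $r/\ell\to s\in(0,\infty)$. Measure space in units of $r$ and time in units of $r^2$. The spatial covariance of $\beta V$ on $\R^2$ becomes $W(x)=\beta^2r^2R(rx)$. Let $\G_{t,t'}(dx,dy)$ be the rescaled fundamental solution of \eqref{e.she} on $\R^2$. Its $n$th moment is the kernel of $e^{(t'-t)H_n}$, where $H_n=\frac12\Delta+\sum_{i<j}W(x_i-x_j)$. By \eqref{e.ell}, this is the critical scaling of \cite{GQT,Tsai} with parameter $2\log(2s)-2\gamma_{\rm Euler}$. We use two known results.

\begin{itemize}
\item[(a)] For each $n$, the operator $H_n$ converges on $L^2(\R^{2n})$, in the norm resolvent sense, to the operator with point interactions of that parameter. The limit is bounded above and depends only on $n$ and $s$. This is \cite[Theorem 1.6]{GQT} when $R$ is the covariance of a mollified white noise, and the main theorem of \cite{GrH} for general even potentials.
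\item[(b)] Consider random measures $\mathcal Z_{t,t'}$ on $\R^4$, indexed by rationals $t<t'$. Suppose that they are independent over non-overlapping intervals, and that their first four moments are given by the limiting semigroups in (a). Suppose also that the composition of $\mathcal Z_{t,t'}$ and $\mathcal Z_{t',t''}$ through an approximate identity converges to $\mathcal Z_{t,t''}$, vaguely in probability. Then the finite-dimensional laws of $\mathcal Z$ are uniquely determined \cite[Section 1.4]{Tsai}.
\end{itemize}

For mollified white noise, the convergence in the next lemma is proved in \cite{Tsai}; see also \cite{DHP}. We recall the deduction in order to cover every $R$.

\begin{lemma}\label{l.shf}
For rational $t>0$, the measure $\G_{0,t}$ converges vaguely in law to a limit that depends only on $s$ and $t$. Moreover, $\limsup_{\beta\to0}\E Y^3_{t\ell^2,w\ell}<\infty$ for all fixed $t,w>0$.
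\end{lemma}

\begin{proof}
The center of mass moves freely, so the spectrum of $H_n$ is a half-line. Thus (a) implies that $H_n$ is bounded above uniformly along the sequence, and that $e^{tH_n}$ converges in norm.

The mean of $\G$ is always the heat kernel, which gives tightness. It also shows that convergence in law extends to multilinear integrals of independent $\G$'s against any function integrable for the mean measure. Indeed, such a function can be approximated in $L^1$ of that measure by functions in $C_c$.

A limit point $\mathcal Z$ is independent over non-overlapping intervals, and has the moments required in (b) by uniform integrability. Let $J$ be the convolution with an element of an approximate identity. Composing $\G_{t,t'}$ and $\G_{t',t''}$ through $J$, and testing with $g\otimes g'\in C_c$, produces an error with second moment
\[
\big(e^{(t'-t)H_2}g^{\otimes2},\,(J-I)^{\otimes2}e^{(t''-t')H_2}g'^{\otimes2}\big)_{L^2}.
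\]
This vanishes when $\beta\to0$ and then $J\to I$. By Fatou's lemma, $\mathcal Z$ has the last property in (b), and the convergence follows.

For the moment bound, take $r=\ell$ and split $Y=\sum_{z\in\Z^2}Y_z$ according to the unit square that contains the endpoint. The bound on $\|e^{tH_4}\|$ gives $\|Y_z\|_4\le C_{t,w}$, while $\E Y_z$ has Gaussian decay in $z$. Now sum the inequality $\|Y_z\|_3\le\|Y_z\|_1^{1/9}\|Y_z\|_4^{8/9}$ over $z$.
\end{proof}

\subsection{Cylinders much smaller than the correlation length}

By \eqref{e.heat}, $G^L_\lambda R_L\le\frac1{\lambda L^2}+\frac{\log L}{2\pi}+C$. So \eqref{e.test} with $g=1$ gives a constant $C_1$ such that
\begin{equation}\label{e.lambda}
L^2\lambda_L\le\frac{2\pi}{\log(\ell/L)-C_1}\qquad\text{if }\log(\ell/L)>C_1 .
\end{equation}

\begin{lemma}\label{l.a}
For small $\beta$ and all $T>0$, we have $a(T)\ge cT/\ell^2$. If $T\to\infty$ and $\ell^2/T\to\infty$, then $a(T)\ge(4\pi-o(1))/\log(\ell^2/T)$.
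\end{lemma}

\begin{proof}
On $\supp R$, we have $\beta^2p_t*R\ge\frac{\beta^2}{4\pi t}e^{-C/t}$. At $z\le1$, the Laplace transform of the right side is at least
\[
\alpha:=\frac{\beta^2}{4\pi}\Big(\log\frac1z-C_2\Big)=1-\frac{\beta^2}{4\pi}\big(\log(z\ell^2)+C_3\big),
\]
for suitable real constants $C_2,C_3$. Suppose that $\alpha>0$. Then there is a function $k(t)\le\beta^2/(4\pi t)$ with $0\le k(t)\le\beta^2p_t*R$ on $\supp R$ and $\int_0^\infty e^{-zt}k(t)dt=\alpha$. Iterate Duhamel's formula for $q_T$, and use $1_{S\le T}\ge e^{-zS}(1-S/T)$ with $S=t_1+\dots+t_j$. This gives
\[
a(T)\ge\beta^2\sum_{j\ge0}\int_{t_1+\dots+t_j\le T}\prod_{i\le j}k(t_i)\,dt
\ge\beta^2\sum_{j\ge0}\Big(\alpha^j-\frac{j\alpha^{j-1}\beta^2}{4\pi zT}\Big)_+ .
\]
For $z=e^{-C_3}\ell^{-2}$, we have $\alpha=1$ and obtain $a(T)\ge2\pi zT$. For $z=1/T$, we obtain $a(T)\ge\frac{4\pi}y(1-\frac1y)$ with $y=\log(\ell^2/T)+C_3$.
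\end{proof}

\begin{proposition}\label{p.small}
If $\beta\to0$ and $\Lambda:=\log(\ell/L)\to\infty$, then $L^2\gamma_L(\beta)\sim-\pi/\Lambda$.
\end{proposition}

\begin{proof}
If $L\le\beta^{-3}$, then $\Lambda\sim2\pi/\beta^2$ and the claim follows from Proposition~\ref{p.pert}. So assume that $L>\beta^{-3}$. The lower bound follows from \eqref{e.lambda} and Lemma~\ref{l.sand}.

For the upper bound, fix a large $M$. Take $m=\lceil\Lambda\rceil\le C\beta^{-2}$, $w=L/m$ and $T=(w/M)^2$. Then $T\to\infty$ and $\log(\ell^2/T)\sim2\Lambda$. By Lemma~\ref{l.a},
\[
\frac1T\int_0^Ta\ge\Big(1-\frac1M\Big)a(T/M)\ge\Big(1-\frac1M-o(1)\Big)\frac{2\pi}\Lambda .
\]
The third moment of $Y_{T,w}$ increases with $\beta$. Raise $\beta$ to the value $\beta'$ with $\ell_{\beta'}^2=T$. Since $\beta'\to0$, Lemma~\ref{l.shf} gives $\E Y_{T,w}^3\le C_M$. Lemma~\ref{l.box} now yields
\[
L^2\gamma_L\le-\big(1-C/M-o(1)\big)\pi/\Lambda+C_M\Lambda^{-2},
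\]
and $M$ is arbitrary.
\end{proof}

\subsection{Cylinders comparable to the correlation length}

Let $\beta\to0$ and $L/\ell\to s\in(0,\infty)$. In this subsection, constants may depend on $s$. We rescale with $r=L$, so that the torus has size $1$. Now $\bar Z_T$ and $f(T)=\E\log\bar Z_T$ refer to the rescaled time, $W_1$ is the periodization of $W$, and $\lambda=L^2\lambda_L>0$ is the top eigenvalue of $H=\Delta+W_1$.

For an integer $m$, we have $R_L\le R_{L/m}$, hence $\lambda_L\le\lambda_{L/m}$. Taking $m$ large and fixed, \eqref{e.lambda} shows that $\lambda\le C$. By Lemma~\ref{l.sand}, $|f(T)|\le CT$. Let $\phi>0$ be the top eigenfunction of $H$, with $\int\phi=1$, and let $k_t$ be the kernel of $e^{tH}$.

\begin{lemma}\label{l.phi}
There is $c_0>0$ such that $\phi\ge c$, $\int e^{2c_0\phi}\le C$ and $k_1(x,y)\le C\phi(x)\phi(y)$.
\end{lemma}

\begin{proof}
We have $\phi=(\lambda-\Delta)^{-1}(W_1\phi)$ and $\int W_1\phi=\lambda$. So $\phi$ is an average of translates of $\int_0^\infty\lambda e^{-\lambda t}p_t^1(x)dt$. This function lies between $c$ and $C(1+\log_+\frac1{|x|})$. The first bound follows, and so does the second by Jensen's inequality.

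The operators $\phi^{-1}e^{t(H-\lambda)}\phi$ form a symmetric Markov semigroup on $L^2(\phi^2dx)$, with Dirichlet form $\int|\nabla g|^2\phi^2$. By the first two bounds and the embedding $H^1\subset L^8$,
\[
\|g\|^2_{L^4(\phi^2dx)}\le\|\phi\|_4\|g\|_8^2\le C\int(|\nabla g|^2+g^2)\phi^2 .
\]
Such a Sobolev inequality bounds the kernel of the semigroup at time $1$, in terms of the Sobolev constant only \cite[Section 2.4]{Dav}. That kernel is $e^{-\lambda}k_1(x,y)/(\phi(x)\phi(y))$.
\end{proof}

The next estimate exchanges the limits $T\to\infty$ and $\beta\to0$.

\begin{proposition}\label{p.glue}
For all $T\ge1$, we have $0\le f(T)/T-L^2\gamma_L(\beta)\le C\log(2T)/T$.
\end{proposition}

\begin{proof}
The first inequality is Lemma~\ref{l.sand}. Cutting at times $T$ and $T+1$ gives
\[
\bar Z_{2T+1}=\bar Z_T\bar Z'_TY,\qquad Y=\iint\rho(x)\Gamma(x,y)\rho'(y)dxdy .
\]
Here $\rho=u(T)/\bar Z_T$ with $u(0)=1$, and $\Gamma$ is the fundamental solution on the torus over $[T,T+1]$. The pair $(\bar Z_T',\rho')$ is built backward in time from $[T+1,2T+1]$, and has the same law as $(\bar Z_T,\rho)$. The three pieces are independent.

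Given $\rho$ and $\rho'$, the variable $Y$ is a chaos with mean at least $\min p^1_{1/2}>0$. Given the difference of two Brownian paths, the endpoint of the first is a Gaussian vector with covariance $\frac12I$, whose density on the torus is bounded. Hence
\[
\E[\Gamma(x_1,y_1)\Gamma(x_2,y_2)]\le Ck_1(x_1-x_2,y_1-y_2).
\]
Let $\mathcal E(\rho)=\iint\rho(x)\rho(y)\phi(x-y)$. By Lemma~\ref{l.phi}, the conditional second moment of $Y$ is at most $C\mathcal E(\rho)\mathcal E(\rho')$. So \eqref{e.C1} gives
\[
f(2T+1)\ge2f(T)-C-\E\log\mathcal E(\rho).
\]
By Jensen's inequality,
\[
c_0\mathcal E(\rho)\le\log\iint u(T,x)u(T,y)e^{c_0\phi(x-y)}dxdy-2\log\bar Z_T .
\]
We also have $\E[u(T,x)u(T,y)]=(e^{TH}1)(x-y)\le Ce^{\lambda T}\phi(x-y)$. With Lemma~\ref{l.phi} and $|f(T)|\le CT$, this gives $\E\mathcal E(\rho)\le CT$. Therefore
\[
f(2T+1)\ge2f(T)-C\log(2T).
\]
Iterate along $T_j=2^j(T+1)-1$ to get $2^{-j}f(T_j)\ge f(T)-C\log(2T)$. As $j\to\infty$, the left side tends to $(T+1)L^2\gamma_L(\beta)$. We conclude using $|f(T)|\le CT$.
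\end{proof}

\begin{proposition}\label{p.conv}
For each integer $T\ge1$, $f(T)$ converges to a limit that depends only on $s$ and $T$.
\end{proposition}

\begin{proof}
By \eqref{e.C2}, $\E\bar Z_T^{-1}\le\E\bar Z_T^2\le e^{CT}$. It is thus enough to prove that $\bar Z_T$ converges in law to a limit depending only on $s$ and $T$. We approximate $\bar Z_T$ by a functional of finitely many planar flows.

Fix an integer $n\ge2$. Let $\tau=1/n$, $t_j=j\tau$ and $I_j=[t_j+\tau^2,t_{j+1}]$ for $0\le j<nT$. For a path $B$ on the torus, let $B^j$ be the lift of $B|_{I_j}$ to $\R^2$ that starts in $Q=[0,1)^2$. Let each $B^j$ move in an independent planar noise, and switch the noise off outside the intervals $I_j$. The resulting chaos $\tilde Z$ has covariance
\[
\tilde K=\sum_j\int_{I_j}W(B^j_t-B'^j_t)dt\ \le\ K=\int_0^TW_1(B_t-B'_t)dt,
\]
where $K$ is the covariance for $\bar Z_T$. With independent copies $\G_j$ of $\G_{0,\tau-\tau^2}$,
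\[
\tilde Z=\int\prod_{j\ge1}p^1_{\tau^2/2}(x_j-y_{j-1})\prod_{j\ge0}1_Q(x_j)\,\G_j(dx_j,dy_j).
\]
By Lemma~\ref{l.shf} and the remark on multilinear integrals in its proof, $\tilde Z$ converges in law to a limit depending only on $s$, $T$ and $n$.

Let $F$ be bounded with $|F''|\le2$. Kahane's inequality for the convex functions $y^2\pm F(y)$ gives
\begin{equation}\label{e.zol}
|\E F(\bar Z_T)-\E F(\tilde Z)|\le\E\bar Z_T^2-\E\tilde Z^2\le\bE[e^K;K\ne\tilde K].
\end{equation}
Here $\bE$ refers to two independent Brownian motions $B,B'$ with uniform starting points. It remains to show that the right side is at most $C_T\tau^{1/10}$ for small $\beta$.

Let $D=B-B'$, and define the probability measure
\[
d\bP^\phi=\|\phi\|_2^{-2}\phi(D_0)\phi(D_T)e^{K-\lambda T}d\bP .
\]
By Lemma~\ref{l.phi}, $e^Kd\bP\le C_Td\bP^\phi$. Under $\bP^\phi$, the following three objects are independent: the uniform point $B_0$, the Brownian increments of $B+B'$, and $D$, which is a stationary reversible diffusion with generator $\Delta+2\nabla\log\phi\cdot\nabla$. In particular, each $B_t$ is uniform and independent of $D$. Also, $\bP^\phi(|D_t|\le\varepsilon)\le C\varepsilon^{7/4}$ by H\"older's inequality and $\|\phi\|_{16}\le C$.

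By the decomposition of Lyons and Zheng \cite{LZ}, the increments of $D$ are half the difference of those of a forward and a backward Brownian motion. So, on an interval of length $\delta$, the path $B$ or $B'$ oscillates by more than $\delta^{2/5}$ with probability at most $C\exp(-c\delta^{-1/5})$. Exclude these events for the intervals $[t_j,t_{j+1}]$ and $[t_j,t_j+\tau^2]$. Take $\beta$ so small that $W$ is supported in $\{|x|\le\tau^{4/5}\}$. If $K\ne\tilde K$, then for some $j$ one of the following holds.
\begin{itemize}
\item The paths interact during $[t_j,t_j+\tau^2]$. Then $|D_{t_j}|\le3\tau^{4/5}$.
\item During $I_j$, the difference of the lifts comes within $\tau^{4/5}$ of $\Z^2\setminus\{0\}$. Then $|D_{t_j}|\le3\tau^{2/5}$, and $B_{t_j}$ is within $4\tau^{2/5}$ of $\partial Q$.
\end{itemize}
Therefore
\[
\bP^\phi(K\ne\tilde K)\le\frac{CT}\tau\big(e^{-c\tau^{-1/5}}+\tau^{7/5}+\tau^{7/10}\tau^{2/5}\big)\le CT\tau^{1/10}.
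\]
Let $\beta\to0$ and then $n\to\infty$ in \eqref{e.zol}. This shows that $\E F(\bar Z_T)$ has a limit depending only on $F$, $s$ and $T$. Since $\bar Z_T$ is tight, the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{t.main}(ii)}

By Propositions~\ref{p.glue} and \ref{p.conv}, for each $s\in(0,\infty)$ there is a number $\Phi(s)\in[0,\infty)$, independent of $R$, such that
\begin{equation}\label{e.limit}
\ell^2\gamma_L(\beta)\to-\Phi(s)\qquad\text{whenever }\beta\to0\text{ and }L/\ell\to s .
\end{equation}
Since this holds along all such sequences, a diagonal argument shows that $\Phi$ is continuous on $(0,\infty)$. The same argument and Proposition~\ref{p.small} give the first statement in \eqref{e.Phi}.

Theorem~\ref{t.comp} with $L=s\ell$ gives, for all $s$ and $\theta$,
\begin{equation}\label{e.sandwich}
(1-\theta)\Phi(s)-\frac{C}{\theta^3s^2}\le\liminf_{\beta\to0}\ell^2|\gamma_\infty|\le\limsup_{\beta\to0}\ell^2|\gamma_\infty|\le\Phi(s).
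\end{equation}
Let $s\to\infty$ and then $\theta\to0$. It follows that $\lim_{\beta\to0}\ell^2|\gamma_\infty|$ and $\lim_{s\to\infty}\Phi(s)$ exist, and have the same finite value $\Phi(\infty)$. The choice $\theta=\frac12s^{-1/2}$ gives the second statement in \eqref{e.Phi}. By Theorem~\ref{t.comp} once more, \eqref{e.limit} also holds for $s=\infty$.

Next we show that $\Phi(\infty)>0$. Apply Lemma~\ref{l.box} with $T=t\ell^2$, $w=M\sqrt T$ and $L=mw$, where $M$ is a large constant. By Lemmas~\ref{l.shf} and \ref{l.a},
\[
s^2\Phi(s)\ge ct-C_t\,m^{-2}\qquad\text{for }s=mM\sqrt t .
\]
Choosing first $t$ and then $m$ large, we see that $s^2\Phi(s)$ is unbounded. So the left side of \eqref{e.sandwich}, with $\theta=\frac12$, is positive for some $s$. Thus $\Phi\ge\Phi(\infty)>0$.

Finally, any sequence $(\beta,L)$ with $\beta\to0$ has a subsequence along which $L/\ell\to s\in[0,\infty]$. Along it, $\ell^2\gamma_L(\beta)/\Phi(L/\ell)\to-1$. This follows from \eqref{e.limit} if $s>0$, and from Proposition~\ref{p.small} and \eqref{e.Phi} if $s=0$. This proves \eqref{e.d2}.\qed

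\section{$1+1$ white noise and further questions}\label{s.disc}

In $d=1$, consider the noise with spatial covariance $\varepsilon^{-1}R(\cdot/\varepsilon)$ on $\bT_L$, where $L\ge\varepsilon L_0$. By scaling, its free energy is $\varepsilon^{-2}\gamma_{L/\varepsilon}(\beta\sqrt\varepsilon)$. For $\beta^2\varepsilon\le1$, \eqref{e.d1b} shows that this equals
\[
-\Big(\frac{\beta^2}{2L}+\frac{\beta^4}{24}\Big)\big(1+O(\beta^2\varepsilon)\big).
\]
So the white noise value of \cite{BGK} is approached at a rate that is uniform in $L$.

Three questions are not settled here. We have no closed formula for $\Phi$, or for $\Phi(\infty)$. The proofs use that the noise is Gaussian, and do not give \eqref{e.plane} for lattice models with general weights. Lastly, let $d\ge3$ and let $\beta$ be such that $\gamma_\infty(\beta)=0$ but $a(\infty)=\infty$. Our theorems then give $L^{-d}\ll|\gamma_L(\beta)|\le CL^{-2}$, but not the exact exponent.

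\begin{thebibliography}{99}
\bibitem{BCT} Q. Berger, F. Caravenna, N. Turchi, \emph{Strong disorder for stochastic heat flow and 2D directed polymers}, preprint (2025).
\bibitem{BL} Q. Berger, H. Lacoin, \emph{The high-temperature behavior for the directed polymer in dimension $1+2$}, Ann. Inst. H. Poincar\'e Probab. Statist. 53 (2017).
\bibitem{BN} Q. Berger, S. Nakajima, \emph{Sharp behavior of the free energy for the two-dimensional directed polymer model}, arXiv:2605.30707.
\bibitem{BGK} \'E. Brunet, Y. Gu, T. Komorowski, \emph{High temperature behaviors of the directed polymer on a cylinder}, arXiv:2110.07368.
\bibitem{CSZ} F. Caravenna, R. Sun, N. Zygouras, \emph{The critical 2d stochastic heat flow}, Invent. Math. 233 (2023).
\bibitem{Chen} W.-K. Chen, \emph{A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses}, arXiv:2311.08351.
\bibitem{CV} F. Comets, V. Vargas, \emph{Majorizing multiplicative cascades for directed polymers in random media}, ALEA 2 (2006).
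\bibitem{Dav} E. B. Davies, \emph{Heat kernels and spectral theory}, Cambridge University Press, 1989.
\bibitem{DHP} H. Drillick, J. Hou, S. Parekh, \emph{A universality result for the critical 2d stochastic heat flow}, arXiv:2609.15832.
\bibitem{FQ} T. Funaki, J. Quastel, \emph{KPZ equation, its renormalization and invariant measures}, Stoch. PDE Anal. Comput. 3 (2015).
\bibitem{GrH} M. Griesemer, M. Hofacker, \emph{From short-range to contact interactions in two-dimensional many-body quantum systems}, Ann. Henri Poincar\'e 23 (2022).
\bibitem{GH} Y. Gu, C. Henderson, \emph{A PDE hierarchy for directed polymers in random environments}, Nonlinearity 34 (2021).
\bibitem{GK} Y. Gu, T. Komorowski, \emph{KPZ on torus: Gaussian fluctuations}, Ann. Inst. H. Poincar\'e Probab. Statist. 60 (2024).
\bibitem{GQ} Y. Gu, J. Quastel, \emph{Integration by parts and invariant measure for KPZ}, arXiv:2409.08465.
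\bibitem{GQT} Y. Gu, J. Quastel, L.-C. Tsai, \emph{Moments of the 2D SHE at criticality}, Probab. Math. Phys. 2 (2021).
\bibitem{Kah} J.-P. Kahane, \emph{Sur le chaos multiplicatif}, Ann. Sci. Math. Qu\'ebec 9 (1985).
\bibitem{Lac} H. Lacoin, \emph{New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$}, Comm. Math. Phys. 294 (2010).
\bibitem{LX} Z. Liu, Z. Xie, \emph{Moments comparison inequalities for critical 2d stochastic heat flow, polymers and GMC}, arXiv:2609.12820.
\bibitem{LZ} T. Lyons, W. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988).
\bibitem{Nak} M. Nakashima, \emph{Free energy of directed polymers in random environment in $1+1$-dimension at high temperature}, Electron. J. Probab. 24 (2019).
\bibitem{Tsai} L.-C. Tsai, \emph{Stochastic heat flow by moments}, arXiv:2410.14657.
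\end{thebibliography}

\end{document}
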